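\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\bb}{\mathbf{b}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Area}{Area}

\begin{document}
\title[A Formula for the SRB Entropy]
{A Formula for the SRB Entropy of Convex Projective Structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct the Sinai-Ruelle-Bowen measure of every closed convex projective manifold of rank one, strictly convex or not, and we compute its entropy in terms of two volumes. The entropy is a locally Lipschitz function of the structure, and it is real analytic in the strictly convex case. On a surface it equals $2\pi|\chi(M)|$ divided by the Hilbert area.
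\end{abstract}
\maketitle

\section{Introduction}

A real projective structure on a closed connected manifold $M$ of dimension $n\geq 2$ is described by a developing map $D:\widetilde M\to\mathbb{RP}^n$ and a holonomy representation $\rho$ of $\pi_1(M)$. We call it \emph{convex} if $D$ is a diffeomorphism onto a bounded convex open subset $\Omega$ of an affine chart. Then $M=\Omega/\Gamma$ with $\Gamma=\rho(\pi_1(M))$. Motion along straight lines at unit speed for the Hilbert metric defines the geodesic flow $\phi^t$ on $HM=(TM\setminus\{0\})/\R_+^*$.

When $\Omega$ is strictly convex, this flow is Anosov, and it preserves a volume only if $\Omega$ is an ellipsoid (Benoist \cite{Be}). The statistics of Lebesgue almost every orbit are given by the Sinai-Ruelle-Bowen (SRB) measure. By the work of Crampon \cite{Cr1,Cr2}, its entropy $h_{SRB}$ is at most $n-1$ and is tied to the flatness of $\partial\Omega$ at a typical point.

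Foulon and Kim \cite{FK1} proved, using a theorem of Contreras \cite{Co}, that $h_{SRB}$ is continuous on the space of strictly convex structures on $M$. In \cite{FK2} they showed that on a surface $h_{SRB}\to0$ forces the Hilbert area to tend to infinity. They left open the converse, as well as the relation between entropy and volume in higher dimensions. Recently \cite{FK3} they described the SRB current, up to a H\"older density, as the product of the Lebesgue measures of $\partial\Omega$ and of the dual boundary. For surfaces this current is Labourie's Liouville current \cite{La}, whose thermodynamic meaning was found by Bridgeman, Canary, Labourie and Sambarino \cite{BCLS2}.

In this paper we compute $h_{SRB}$, and we do so without strict convexity. A point of $\partial\Omega$ is \emph{strongly extremal} if it lies on no nontrivial segment of $\partial\Omega$. The structure has \emph{rank one} if such a point exists. By Zimmer's theorem \cite{Zi} (see \cite[\S1.1]{Bl1}), this excludes only the reducible domains and the symmetric domains of higher rank. For instance, Benoist's non-strictly convex $3$-manifolds \cite{Be4} have rank one, and their geodesic flows are neither $C^1$ nor Anosov. The measure of maximal entropy in rank one was studied by Bray \cite{Br} and Blayac \cite{Bl2}. We know of no earlier construction of an SRB measure in this generality.

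For $x\in\Omega$ let $K_x=(\Omega-x)^\circ\subset T_x^*\Omega$ be the polar body. For a convex body $K$, write $|K|$ for its volume and $W(K)$ for the mixed volume $V(K,\dots,K,-K)$. The densities $|K_x|\,dx$ and $W(K_x)\,dx$ are projectively invariant. With $\omega_n$ the volume of the Euclidean unit ball, set
$$V_0=\frac1{\omega_n}\int_M|K_x|\,dx,\qquad V_1=\frac1{\omega_n}\int_MW(K_x)\,dx .$$

\begin{theorem}\label{main}
Let $M$ be a closed convex projective $n$-manifold of rank one. There is an invariant probability measure $\mu_{SRB}$ on $HM$ such that, for Lebesgue almost every $w$ and every continuous function $\varphi$,
$$\lim_{T\to\infty}\frac1T\int_0^T\varphi(\phi^tw)\,dt=\int\varphi\,d\mu_{SRB}.$$
It is ergodic, has $n-1$ positive and $n-1$ negative Lyapunov exponents, and satisfies the Pesin formula. Its entropy is
\begin{equation}\label{formula}
h_{SRB}=2\,\frac{nV_0-V_1}{V_0+V_1}.
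\end{equation}
\end{theorem}

The right side of (\ref{formula}) involves no dynamics, which is what allows us to follow $h_{SRB}$ along deformations of flows that are not Anosov. Fix a finite generating set of $\pi_1(M)$, and let $|\rho-\rho'|$ be the maximum of $\|\rho(\gamma)-\rho'(\gamma)\|$ over the generators.

\begin{theorem}\label{regularity}
Let $M$ be a closed manifold.
\begin{enumerate}
\item Each rank one structure on $M$ has a neighborhood and a constant $C$ such that any two rank one structures in that neighborhood satisfy
$$|h_{SRB}(\rho)-h_{SRB}(\rho')|\leq C|\rho-\rho'|.$$
\item The function $h_{SRB}$ is real analytic along every real analytic family of holonomies of strictly convex structures on $M$.
\end{enumerate}
\end{theorem}

In dimension two the numerator of (\ref{formula}) is a topological invariant. Let $\Area(M)$ be the Holmes-Thompson area of the Hilbert metric.

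\begin{theorem}\label{surface}
For every convex projective structure on a closed surface $M$ of negative Euler characteristic,
$$h_{SRB}\cdot\Area(M)=2\pi|\chi(M)|.$$
\end{theorem}

For such a surface, $\partial\Omega$ is approximately $\alpha$-regular at Lebesgue almost every point, with a constant exponent $\alpha_{SRB}=2/h_{SRB}$ \cite{FK1}. This means that, if $\partial\Omega$ is written as the graph of a function $g$ over its tangent line, then $\log(g(t)+g(-t))/\log|t|\to\alpha_{SRB}$ as $t\to0$. The next statement contains the converse asked for in \cite{FK2}.

\begin{corollary}\label{shape}
On a closed surface, $\alpha_{SRB}=\Area(M)/(\pi|\chi(M)|)$. Along any sequence of structures on $M$, the entropy $h_{SRB}$ tends to zero if and only if the Hilbert area tends to infinity.
\end{corollary}

Continuity also holds when the topology of $M$ varies. Let $\mathcal B_n$ be the compact space of pointed properly convex open sets $(\Omega,x)$ up to projective equivalence. Let $\nu_M$ be the law of $[\Omega,x]\in\mathcal B_n$ when $x\in M$ is distributed proportionally to $|K_x|\,dx$.

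\begin{corollary}\label{varying}
Let $M_k$ be closed convex projective $n$-manifolds of rank one. If $\nu_{M_k}$ converges weakly, then $h_{SRB}(M_k)$ converges. Moreover $h_{SRB}(M_k)\to0$ if and only if $\nu_{M_k}$ tends to the Dirac mass at the simplex.
\end{corollary}

Blayac \cite{Bl1} proved that in rank one the extremal points are dense in $\partial\Omega$. The proof of Theorem \ref{main} gives more.

\begin{corollary}\label{extremal}
If $\Omega/\Gamma$ is a closed manifold of rank one, then Lebesgue almost every point of $\partial\Omega$ is strongly extremal.
\end{corollary}

\subsection*{Remarks}
\begin{itemize}
\item We obtain $\mu_{SRB}$ from the Liouville measure of the reversed Funk metric by a change of time. The projective invariance of the Funk metric up to exact forms, and hence of $V_0$, is taken from Faifman \cite{Fa}. See \cite{Ta,FM} for other recent work on Holmes-Thompson volumes of convex projective manifolds.
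\item Part (2) of Theorem \ref{regularity} is a direct application of the thermodynamic formalism of \cite{BCLS1}. No other proof below uses that formalism.
\item Ergodicity is proved by Hopf's argument, and the lower bound for the entropy is in the spirit of Ma\~n\'e \cite{Ma}. Theorem \ref{surface} comes from computing a Chern-Simons invariant \cite{CS} in two ways.
\end{itemize}

\section{Preliminaries}

\subsection{Projective structure}
We regard $\Omega$ as a bounded subset of $\R^n$ containing $0$. Let $\cC\subset\R^{n+1}$ be the open cone over $\Omega\times\{1\}$. Holonomies are lifted to $SL^\pm(n+1,\R)$ so as to preserve $\cC$. We fix a compact set $\mathcal D\subset\Omega$ with $\Gamma\mathcal D=\Omega$. A boundary point is \emph{smooth} if it has only one supporting hyperplane. Almost every boundary point of a convex body is smooth.

An element $w=(x,[v])\in H\Omega$ determines an oriented chord, with endpoints $w^-,w^+\in\partial\Omega$. Write $x=(1-\tau)w^-+\tau w^+$. If $x_t$ and $\tau_t$ correspond to $\phi^tw$, then
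\begin{equation}\label{time}
\frac{\tau_t}{1-\tau_t}=e^{2t}\frac{\tau_0}{1-\tau_0},\qquad dt=\frac{d\tau}{2\tau(1-\tau)}.
\end{equation}
The Hilbert distance is $d_\Omega(x_0,x_t)=|t|$.

We use the following classical theorems.
\begin{itemize}
\item (Benz\'ecri \cite{Bz}) The projective group acts properly and cocompactly on pointed properly convex open sets. Thus $\mathcal B_n$ is compact and Hausdorff.
\item (Vey \cite{Ve}; see \cite[\S1.1]{Bl1}) If $M$ has rank one, then $\Gamma$ acts irreducibly on $\R^{n+1}$.
\item (See \cite{Be}) The dual action of $\Gamma$ on the dual domain is cocompact. If $M$ is a surface with $\chi(M)<0$, then $\Omega$ is strictly convex with $C^1$ boundary.
\end{itemize}
The next lemma also goes back to Vey.

\begin{lemma}\label{minimal}
In rank one, every nonempty closed $\Gamma$-invariant set $Z\subset\partial\Omega$ contains every extremal point $p$ of $\overline\Omega$.
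\end{lemma}
\begin{proof}
By irreducibility the convex hull of $Z$ has an interior point $o$, so it contains $\Gamma o$. Take points of $\Gamma o$ at bounded Hilbert distance from a sequence in $\Omega$ tending to $p$. They tend to $p$, because $p$ is extremal. Hence $p$ is in the convex hull of $Z$, and therefore in $Z$.
\end{proof}

\subsection{The Funk metric and mixed volumes}
The Funk norm $f(x,v)=\inf\{r>0:x+v/r\in\Omega\}$ is the support function of $K_x$. The Hilbert norm is $F(x,v)=\frac12(f(x,v)+f(x,-v))$.

Let $S_K$ be the surface area measure of a convex body $K$, a measure on the unit sphere. We recall from \cite[Ch.~5]{Sc} that
\begin{equation}\label{mixed}
\begin{gathered}
\int f(x,u)\,dS_{K_x}(u)=n|K_x|,\qquad
\int f(x,-u)\,dS_{K_x}(u)=nW(K_x),\\
\int u\,dS_{K_x}(u)=0 .
\end{gathered}
\end{equation}
If $g$ is positively homogeneous of degree one and $L$ is linear and invertible, then
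\begin{equation}\label{covariance}
\int g\,dS_{(L^T)^{-1}(K+p)}=|\det L|^{-1}\int g\circ L\,dS_K .
\end{equation}

Let $\gamma\in SL^\pm(n+1,\R)$, and write $\gamma(x,1)=c(x)(\gamma x,1)$. Assume that the affine function $c$ is positive on $\overline\Omega$. Then $|\det d\gamma|=c^{-n-1}$ and
$$\gamma(x+tv)=\gamma x+\frac{t}{1+t\,d\log c(v)}\,d\gamma(v).$$
It follows, as in \cite{Fa}, that
\begin{equation}\label{funk}
f_{\gamma\Omega}(\gamma x,d\gamma(v))=f_\Omega(x,v)+d\log c(v).
\end{equation}
In other words $\gamma$ changes $K_x$ by the cotangent map and a translation. This gives the invariance of $|K_x|\,dx$ and $W(K_x)\,dx$.

Fix a smooth $\Gamma$-invariant volume $\vol=e^{(n+1)\psi}dx$ on $\Omega$. Then $\psi\circ\gamma=\psi+\log c$ for $\gamma\in\Gamma$. So the lift $\hat x=e^{\psi(x)}(x,1)$ is equivariant, and $\bar f=f-d\psi$ is $\Gamma$-invariant.

Let $\beta(x,y)$ be the integral of $\bar f$ along the segment from $x$ to $y$. It is the Funk distance plus $\psi(x)-\psi(y)$, so it satisfies the triangle inequality. By compactness $|\bar f|\leq CF$, so $|\beta|\leq Cd_\Omega$. Hence $\beta$ is Lipschitz for $d_\Omega$ in each variable.

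Define
\begin{align*}
J_t(w)&=\Big(\frac{\tau_t}{\tau_0}\Big)^n\,\frac{1-\tau_t}{1-\tau_0}\,e^{(n+1)(\psi(x_t)-\psi(x_0))},\\
\Lambda(x,[v])&=\frac{n\bar f(x,-v)-\bar f(x,v)}{F(x,v)}.
\end{align*}
The function $\Lambda$ is continuous on $HM$. For $t\geq0$, the Funk distance from $x_0$ to $x_t$ is $\log\frac{1-\tau_0}{1-\tau_t}$, and that from $x_t$ to $x_0$ is $\log\frac{\tau_t}{\tau_0}$. Therefore
\begin{equation}\label{jacobian}
\log J_t(w)=n\beta(x_t,x_0)-\beta(x_0,x_t)=\int_0^t\Lambda(\phi^sw)\,ds .
\end{equation}

\subsection{Lyapunov exponents}
The flow $\phi^t$ need not be $C^1$, but its orbits form a smooth foliation. Let $N$ be the normal bundle of this foliation and $\Phi^t:N_w\to N_{\phi^tw}$ its linear holonomy. By the Lyapunov exponents of $\phi^t$ we mean those of the continuous cocycle $\Phi^t$. For a $C^1$ flow these are the usual exponents, with the flow direction omitted.

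For an ergodic measure $\nu$, let $\chi^+(\nu)$ be the sum of the positive exponents. Ruelle's inequality \cite{Ru} reads
\begin{equation}\label{ruelle}
h_\nu(\phi)\leq\chi^+(\nu).
\end{equation}
It applies because $\phi^t$ is a continuous time change of a smooth flow, and a time change multiplies both sides by the same factor, by the theorems of Abramov \cite{Ab} and Birkhoff. Equality in (\ref{ruelle}) is the Pesin formula.

An element of $N_w$ is an infinitesimal variation of the line of $w=(x,[v])$, that is, an affine map $Y$ from this line to $\R^n/\R v$. The conditions $Y(w^-)=0$ and $Y(w^+)=0$ define continuous invariant subbundles $E^u$ and $E^s$ respectively, and $N=E^u\oplus E^s$. Evaluation at $x$ identifies each of them with $T_x\Omega/\R v$. We give this space the quotient of the Hilbert norm, and the volume obtained by contracting $\vol$ with the Hilbert unit vector in $[v]$.

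The following lemma is elementary; compare \cite{Be,Cr2} for the strictly convex case.

\begin{lemma}\label{contraction}
\begin{enumerate}
\item For $t\geq0$ we have $\|\Phi^t|E^s\|\leq1$ and $\|\Phi^{-t}|E^u\|\leq1$.
\item If $w^+$ is smooth, then $\|\Phi^t|E^s_w\|\to0$ as $t\to\infty$, and any two orbits ending at $w^+$ are asymptotic after a shift of time. The same holds for $w^-$ and $E^u$ in negative time.
\item We have $\det(\Phi^t|E^u_w)=J_t(w)$, and $\chi^+(\nu)=\int\Lambda\,d\nu$ for every ergodic $\nu$.
\end{enumerate}
\end{lemma}
\begin{proof}
In the affine chart, $\Phi^t$ acts on $E^s$ as multiplication by $r=(1-\tau_t)/(1-\tau_0)$. Let $\kappa_r$ be the homothety with center $w^+$ and ratio $r$. It sends $x_0$ to $x_t$, so
$$F_\Omega(x_t,rz)=F_{\kappa_r^{-1}\Omega}(x_0,z).$$
Since $\kappa_r^{-1}\Omega\supset\Omega$ for $r\leq1$, we get (1) for $E^s$. Reversing time gives it for $E^u$.

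If $w^+$ is smooth, then $\kappa_r^{-1}\Omega$ increases to a half-space as $r\to0$. The norm above then tends to $0$ for all $z$ parallel to the supporting hyperplane, and such $z$ represent all of $\R^n/\R v$.

Given two chords ending at $w^+$, choose points $x,x'$ on them with $x'-x$ parallel to that hyperplane. Then
$$d_\Omega(\kappa_rx,\kappa_rx')=d_{\kappa_r^{-1}\Omega}(x,x')\to0 .$$
By (\ref{time}), each of $\kappa_rx$ and $\kappa_rx'$ is reached at a time $-\frac12\log r+\mathrm{const}+o(1)$. So the base points are asymptotic after a shift of time. The orbits in $HM$ are then asymptotic too, since an element of $H\Omega$ depends continuously on its base points at times $0$ and $1$, and $M$ is compact. This proves (2).

On $E^u$ the map $\Phi^t$ is multiplication by $\tau_t/\tau_0$. The Hilbert unit vector is $2\tau(1-\tau)(w^+-w^-)$. Hence
$$\det(\Phi^t|E^u_w)=\Big(\frac{\tau_t}{\tau_0}\Big)^{n-1}
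\frac{\tau_t(1-\tau_t)e^{(n+1)\psi(x_t)}}{\tau_0(1-\tau_0)e^{(n+1)\psi(x_0)}}=J_t(w).$$
By (1), the exponents are nonnegative on $E^u$ and nonpositive on $E^s$. So $\chi^+$ is the sum of the exponents on $E^u$, and (\ref{jacobian}) gives (3).
\end{proof}

\subsection{Deformation of the representation}
Pairs $(D,\rho)$ carry the topology of smooth convergence of $D$ on compact sets and pointwise convergence of $\rho$. We need a quantitative form of the continuity of the domain.

\begin{proposition}\label{domain}
A rank one structure $(D_0,\rho_0)$ has a neighborhood $U$ and a constant $C$ with the following property. The domains of any two convex structures $(D,\rho),(D',\rho')\in U$ are at Hausdorff distance at most $C|\rho-\rho'|$.
\end{proposition}
\begin{proof}
We work with closed cones, and a star denotes the closed dual cone.

\emph{Step 1: continuity at $\rho_0$.} Let $\cC_\infty$ be a limit of closed cones of structures tending to $(D_0,\rho_0)$. It is convex and $\rho_0$-invariant, contains $\cC_0$, and lies in a half-space. By irreducibility it contains no line. So its interior defines a properly convex domain $\Omega_\infty\supset\Omega_0$, on which the discrete group $\Gamma=\rho_0(\pi_1(M))$ acts properly. Then $\Omega_0=\Gamma\mathcal D$ is open and closed in $\Omega_\infty$, and the two domains are equal.

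\emph{Step 2: contraction.} Consider the compact set
$$I=\{(b,\eta)\in\overline{\cC_0}\times\cC_0^*:\ |b|=|\eta|=1,\ \eta(b)=0\}.$$
We claim that $\inf_{\gamma\in\Gamma}|\gamma b|\,|\eta\circ\gamma^{-1}|=0$ for every $(b,\eta)\in I$.

Fix $o\in\cC_0$, put $y_t=o+tb$ for $t>0$, and choose $\gamma_t$ such that $\gamma_ty_t$ projects into $\mathcal D$. The last coordinate is comparable to the norm on $\overline{\cC_0}$, and $\gamma_ty_t-t\gamma_tb\in\cC_0$. So $t|\gamma_tb|\leq C|\gamma_ty_t|$. Since $\mathcal D$ is compact in $\Omega_0$, we also have
$$|\eta\circ\gamma_t^{-1}|\,|\gamma_ty_t|\leq C\eta(y_t)=C\eta(o).$$
The claim follows by letting $t\to\infty$.

By compactness there are a finite set $\Sigma\subset\pi_1(M)$ and neighborhoods $I'$ of $I$ and $U$ of $(D_0,\rho_0)$ with the following property. For $(y,\eta)\in I'$ and two structures in $U$, some $\gamma\in\Sigma$ satisfies
\begin{equation}\label{half}
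|\rho'(\gamma)y|\,|\eta\circ\rho(\gamma)^{-1}|\leq\tfrac12 .
\end{equation}

\emph{Step 3: conclusion.} Let $\cC,\cC'$ be the cones of the two structures. Let $\delta$ be the largest distance from a unit vector of $\overline{\cC'}$ to $\overline\cC$, and suppose $\delta>0$. Then $\delta$ is the maximum of $-\eta(y)$ over unit vectors $y\in\overline{\cC'}$ and $\eta\in\cC^*$. By Step 1, a maximizing pair $(y,\eta)$ lies in $I'$ if $U$ is small enough. With $\gamma$ as in (\ref{half}),
\begin{align*}
\delta&=-\big(\eta\circ\rho(\gamma)^{-1}\big)\big(\rho'(\gamma)y\big)+\eta\big(\rho(\gamma)^{-1}\rho'(\gamma)y-y\big)\\
&\leq\tfrac12\delta+C|\rho-\rho'| .
\end{align*}
Thus $\delta\leq2C|\rho-\rho'|$. Exchanging the two structures finishes the proof.
\end{proof}

\section{The Sinai-Ruelle-Bowen measure entropy and applications}

In this section $M=\Omega/\Gamma$ is closed and has rank one.

\subsection{The measure}
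For a convex body $K$ with $0$ in its interior, the cone measure on $\partial K$ is $\langle p,u(p)\rangle\,d\mathcal H^{n-1}(p)$, where $u(p)$ is the outer unit normal. It gives a set $A$ the mass $n|[0,1]\cdot A|$. Let $\sigma$ be the cone measure on $\partial\Omega^\circ$.

Each $\xi\in\partial\Omega^\circ$ defines a supporting affine function $\ell_\xi(x)=1-\langle\xi,x\rangle$ of $\Omega$. If $\xi$ is a smooth point of $\partial\Omega^\circ$, then $\ell_\xi$ vanishes at exactly one point $b(\xi)\in\partial\Omega$. For such $\xi$ put
$$\iota_\xi:\Omega\to H\Omega,\qquad \iota_\xi(x)=(x,[x-b(\xi)]).$$
Its image is the union of the orbits issuing from $b(\xi)$. With $\tau$ evaluated at $\iota_\xi(x)$, define
\begin{equation}\label{measure}
m_\xi=(\iota_\xi)_*\Big(\frac{dx}{2(1-\tau)\,\ell_\xi(x)^n}\Big),\qquad m=\int m_\xi\,d\sigma(\xi).
\end{equation}

\begin{lemma}\label{invariance}
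Each $m_\xi$ is invariant under the flow, and
\begin{equation}\label{fibre}
\int\varphi\,dm=\int_\Omega\int\varphi(x,[-u])\,F(x,u)\,dS_{K_x}(u)\,dx .
\end{equation}
The measure $m$ is $\Gamma$-invariant. On the quotient,
\begin{equation}\label{masses}
m(HM)=\frac{n\omega_n}2(V_0+V_1),\qquad\int_{HM}\Lambda\,dm=n\omega_n(nV_0-V_1).
\end{equation}
\end{lemma}
\begin{proof}
Take polar coordinates centered at $b(\xi)$, with angular variable $\theta$. Since $\ell_\xi(x)=-\langle\xi,x-b(\xi)\rangle$, we have
$$\frac{dx}{\ell_\xi(x)^{n}}=\frac{d\tau}\tau\,\frac{d\theta}{|\langle\xi,\theta\rangle|^{n}} .$$
By (\ref{time}), $m_\xi=|\langle\xi,\theta\rangle|^{-n}\,d\theta\,dt$, which is flow invariant.

Now fix $x$. The map $\xi\mapsto p=\xi/\ell_\xi(x)$ is the radial bijection from $\partial\Omega^\circ$ onto $\partial K_x$. So it carries $\ell_\xi(x)^{-n}d\sigma$ to the cone measure of $K_x$. The vector $b(\xi)-x$ is an outer normal of $K_x$ at $p$, and $\langle p,b(\xi)-x\rangle=1$. Hence it equals $u(p)/\langle p,u(p)\rangle$, and
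$$\frac1{2(1-\tau)}=F(x,b(\xi)-x)=\frac{F(x,u(p))}{\langle p,u(p)\rangle}.$$
As $S_{K_x}$ is the image of $\mathcal H^{n-1}$ under $p\mapsto u(p)$, this proves (\ref{fibre}).

The integrand in (\ref{fibre}) is homogeneous of degree one in $u$, and $F$ is $\Gamma$-invariant. So (\ref{covariance}) and (\ref{funk}) show that $m$ is $\Gamma$-invariant. Finally
$$\Lambda(x,[-u])F(x,u)=nf(x,u)-f(x,-u)-(n+1)\,d\psi(u),$$
and (\ref{masses}) follows from (\ref{mixed}).
\end{proof}

Let $\mu=m/m(HM)$, a flow invariant probability measure on $HM$. This will be $\mu_{SRB}$.

\subsection{Ergodicity}
Hopf's argument needs smooth endpoints. The points $b(\xi)$ are not distributed according to Lebesgue measure on $\partial\Omega$, so their smoothness has to be proved. We use Benz\'ecri's observation \cite{Bz} that magnifying a corner produces a triangle.

\begin{proposition}\label{smooth}
For $\sigma$-almost every $\xi$, the point $b(\xi)$ is smooth.
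\end{proposition}
\begin{proof}
Let $\mathcal T\subset H\Omega$ be the set of $w$ whose chord lies in a plane that meets $\Omega$ in a triangle. It is $\Gamma$-invariant. It is closed, because sections by planes meeting $\Omega$ vary continuously.

Suppose that $w^-$ is not smooth and that $\gamma_k\phi^{-t_k}w\to w$ for some $\gamma_k\in\Gamma$ and $t_k\to\infty$. We claim that $w\in\mathcal T$. Choose a plane $\Pi$ containing the chord, on which two supporting hyperplanes at $w^-$ have different traces. Then $w^-$ is a corner of $\Pi\cap\Omega$. Apply the homothety with center $w^-$ sending $x_{-t_k}$ to $x_0$. The images of $\Pi\cap\Omega$ exhaust a sector of angle less than $\pi$, which is a projective triangle. So $[\Pi\cap\Omega,x_{-t_k}]$ tends to the triangle in $\mathcal B_2$.

Along a subsequence, $\gamma_k\Pi$ tends to a plane $\Pi'$ containing the chord of $w$. The same sequence in $\mathcal B_2$ then tends to $[\Pi'\cap\Omega,x_0]$. Since $\mathcal B_2$ is Hausdorff, $\Pi'\cap\Omega$ is a triangle. This proves the claim.

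By Poincar\'e recurrence, $m$-almost every $w$ with $w^-$ not smooth belongs to $\mathcal T$. If the proposition fails, there is therefore a $\xi$ such that $\iota_\xi(x)\in\mathcal T$ for almost every $x$, hence for every $x$. The closed $\Gamma$-invariant set
$$Z=\{b\in\partial\Omega:\ (x,[x-b])\in\mathcal T\text{ for all }x\in\Omega\}$$
is then nonempty. By Lemma \ref{minimal} it contains a strongly extremal point. But every point of $Z$ lies on a side of a triangular section, a contradiction.
\end{proof}

\begin{proposition}\label{ergodic}
The measure $\mu$ is ergodic, and Lebesgue almost every forward orbit is equidistributed with respect to $\mu$. Its exponents are positive on $E^u$ and negative on $E^s$.
\end{proposition}
\begin{proof}
Suppose that $b(\xi)$ is smooth. The chords issuing from it end exactly at the points of the open set
$$O_\xi=\{z\in\partial\Omega:\ell_\xi(z)>0\}.$$
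By convexity, the correspondence between the direction of such a chord and its endpoint is locally bi-Lipschitz, so it preserves null sets. In particular, by Proposition \ref{smooth}, both endpoints of $\mu$-almost every orbit are smooth.

Let $\varphi$ be continuous on $HM$. Call $\xi$ \emph{good} if $b(\xi)$ is defined and smooth, and if the forward and backward time averages of $\varphi$ exist and agree $m_\xi$-almost everywhere. By Birkhoff's theorem and Proposition \ref{smooth}, almost every $\xi$ is good.

For good $\xi$, Lemma \ref{contraction}(2) shows that the backward average is a constant $c(\xi)$ on $\iota_\xi(\Omega)$. Apply the same lemma in positive time. We find that, for almost every $z\in O_\xi$, the forward average exists and equals $c(\xi)$ on \emph{every} orbit ending at $z$.

Any two sets $O_\xi$ meet in a nonempty open set, because $\partial\Omega$ is not contained in two hyperplanes. So $c(\xi)$ is independent of the good point $\xi$, and it equals $\int\varphi\,d\mu$. Since $\varphi$ is arbitrary, $\mu$ is ergodic.

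Good points are dense in $\partial\Omega^\circ$, so finitely many of their sets $O_\xi$ cover $\partial\Omega$. Hence, at every $x$ and in almost every direction, the forward average equals $\int\varphi\,d\mu$. Letting $\varphi$ run through a countable dense set gives the equidistribution.

By Lemma \ref{contraction}, $\log\|\Phi^t|E^s\|$ is nonpositive and tends to $-\infty$ almost everywhere. So its integral is negative for some $t>0$. By the subadditive ergodic theorem, the largest exponent on $E^s$ is negative. The argument for $E^u$ is symmetric.
\end{proof}

\subsection{The entropy}

\begin{proof}[Proof of Theorem \ref{main}]
By (\ref{ruelle}), Lemma \ref{contraction}(3) and (\ref{masses}),
$$h_\mu(\phi)\leq\chi^+(\mu)=\int\Lambda\,d\mu=2\,\frac{nV_0-V_1}{V_0+V_1}.$$
In view of Proposition \ref{ergodic}, it remains to prove that $h_\mu(\phi)\geq\int\Lambda\,d\mu$.

For $w\in H\Omega$ based in $\mathcal D$ and $T\in\mathbb N$, put
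$$B_T(w)=\{w':\ d_\Omega(x'_0,x_0)\leq1,\ d_\Omega(x'_T,x_T)\leq1\}.$$
The constants below do not depend on $w$, $T$ or $\xi$. Since $\beta$ is Lipschitz, (\ref{jacobian}) gives $J_T(w')\geq J_T(w)/C$ for $w'\in B_T(w)$.

Write $m_\xi=(\iota_\xi)_*(k_\xi\vol)$, where
$$k_\xi=\frac{e^{-(n+1)\psi}}{2(1-\tau)\,\ell_\xi^{\,n}} .$$
These functions are uniformly bounded on the closed $1$-neighborhood of $\mathcal D$. Along a chord issuing from $b(\xi)$, the function $\ell_\xi$ is proportional to $\tau$. So for $w'\in B_T(w)\cap\iota_\xi(\Omega)$,
$$k_\xi(x'_T)=\frac{k_\xi(x'_0)}{J_T(w')}\leq\frac{C}{J_T(w)}.$$
Hilbert balls of radius one have bounded volume. Therefore
$$m_\xi(B_T(w))=m_\xi(\phi^TB_T(w))\leq C/J_T(w),$$
and integration in $\xi$ gives $m(B_T(w))\leq C/J_T(w)$.

Let $\mathcal Q$ be a finite Borel partition of $HM$, and let $\mathcal Q_T=\bigvee_{j=0}^T\phi^{-j}\mathcal Q$. Suppose that the diameter of $\mathcal Q$ is small enough. By uniform continuity, two orbit segments that visit the same atoms at times $0,1,\dots,T$ have lifts that stay close throughout. So the atom $\mathcal Q_T(w)$ lies in the projection of $B_T(w)$. By (\ref{jacobian}),
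$$H_\mu(\mathcal Q_T)=-\int\log\mu(\mathcal Q_T(w))\,d\mu(w)\geq T\int\Lambda\,d\mu-C .$$
Divide by $T$ and let $T\to\infty$.
\end{proof}

\subsection{Dependence on the structure}

\begin{proof}[Proof of Theorem \ref{regularity}(1)]
By (\ref{formula}) it suffices to show that $V_0$ and $V_1$ are Lipschitz near a rank one structure $(D_0,\rho_0)$. Let $\mathcal F\subset\widetilde M$ be a compact set whose translates cover $\widetilde M$. Choose a smooth function $\zeta\geq0$ with compact support in $\Omega_0$, equal to $1$ near $D_0(\mathcal F)$. Choose a compact set $\mathcal F'$ such that $\operatorname{supp}\zeta$ lies in the interior of $D_0(\mathcal F')$.

For $(D,\rho)$ near $(D_0,\rho_0)$, we have $\zeta=1$ on $D(\mathcal F)$ and $\operatorname{supp}\zeta\subset D(\mathcal F')$. So on $\operatorname{supp}\zeta$ the sum $\sum_\gamma\zeta\circ\rho(\gamma)$ is at least $1$, and it involves only the finitely many $\gamma$ with $\gamma\mathcal F'\cap\mathcal F'\neq\emptyset$. Hence $\zeta_\rho=\zeta/\sum_\gamma\zeta\circ\rho(\gamma)$ is Lipschitz in $\rho$ for the uniform norm. Moreover
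$$\omega_nV_0=\int\zeta_\rho\,|K_x|\,dx,\qquad\omega_nV_1=\int\zeta_\rho\,W(K_x)\,dx .$$
By Proposition \ref{domain}, the polar bodies of two nearby structures satisfy $K_x\subset(1+C|\rho-\rho'|)K'_x$ for $x\in\operatorname{supp}\zeta$, and symmetrically. Mixed volumes are monotone and homogeneous, so the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{regularity}(2)]
By (\ref{formula}) we may pass to the orientation cover. Let $\rho_z$ be the family, with values in $SL(n+1,\R)$. Denote by $\lambda_1$ and $\lambda_{n+1}$ the largest and smallest moduli of eigenvalues. The representations $\rho_z$ and their duals are projective Anosov \cite{Be,GW}. We use the following results of \cite[\S\S3--6]{BCLS1}.
\begin{itemize}
\item The Gromov geodesic flow of $\pi_1(M)$ can be taken to be a transitive metric Anosov flow.
\item For an analytic family of projective Anosov representations there is, locally in $z$, an analytic family of positive H\"older functions on this flow with periods $\log\lambda_1(\rho_z(\gamma))$.
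\item The pressure $\mathbf P$ is analytic on H\"older functions, and its derivative is integration against the unique equilibrium state.
\end{itemize}
Let $a_z$ and $a_z^*$ be the functions attached to $\rho_z$ and to its dual. Their periods are $\log\lambda_1$ and $-\log\lambda_{n+1}$.

Along a closed geodesic of period $T$, the holonomy multiplies the two components $e^\psi\tau\,(w^+,1)$ and $e^\psi(1-\tau)(w^-,1)$ of $\hat x$ by $\lambda_1$ and $\lambda_{n+1}$. So $T=\frac12\log(\lambda_1/\lambda_{n+1})$ and $J_T=\lambda_1^n\lambda_{n+1}$. The Hilbert flow is H\"older orbit equivalent to the Gromov flow. By Liv\v sic's theorem it is conjugate to the time change by $(a_z+a_z^*)/2$.

If the invariant probability measure $\nu$ of the Gromov flow corresponds to $\nu'$ on $HM$, then
$$h_{\nu'}=\frac{2h_\nu}{\int(a_z+a^*_z)\,d\nu},\qquad
\int\Lambda\,d\nu'=\frac{2\int(na_z-a^*_z)\,d\nu}{\int(a_z+a^*_z)\,d\nu}.$$
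The first identity is Abramov's formula. The second holds for periodic measures, and these are dense.

By (\ref{ruelle}), $h_\nu\leq\int(na_z-a_z^*)\,d\nu$ for every ergodic $\nu$. Equality holds for the measure $\nu_z$ corresponding to $\mu_{SRB}$. So $\nu_z$ is the equilibrium state of $a_z^*-na_z$. For any analytic family $g_z$ of H\"older functions,
$$\int g_z\,d\nu_z=\frac{\partial}{\partial s}\Big|_{s=0}\mathbf P(a_z^*-na_z+sg_z)$$
is analytic in $z$. The second identity now shows that $h_{SRB}$ is analytic.
\end{proof}

\subsection{Surfaces}

\begin{proof}[Proof of Theorem \ref{surface}]
The dual unit ball of $F$ is $\frac12(K_x-K_x)$, whose area is $\frac12(|K_x|+W(K_x))$. So $\Area(M)=\frac12(V_0+V_1)$, and $m(HM)=2\pi\Area(M)$ by (\ref{masses}). Since $h_{SRB}=\int\Lambda\,d\mu\geq0$, we have to prove that
\begin{equation}\label{goal}
\Big|\int_{HM}\Lambda\,dm\Big|=4\pi^2|\chi(M)| .
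\end{equation}
Both sides double in a double cover, so we may assume that $\Gamma\subset SL(3,\R)$.

Let $\mathcal E$ be the quotient by $\Gamma$ of the manifold of matrices $g=(e_1,e_2,e_3)\in SL(3,\R)$ such that $e_1+e_3=\hat x$ for some $x\in\Omega$. Send $g$ to $(x,[v])$, where $e_1\equiv(v,0)$ modulo $\hat x$. This makes $\mathcal E$ a bundle over $HM$. In a fiber, $e_1$ ranges over an open half-plane and then $e_2$ over an affine plane. The fibers are thus contractible, and any two continuous sections are homotopic.

Put $A=g^{-1}dg$. The form $\Theta=\tr(A\wedge A\wedge A)$ is closed and bi-invariant, so it defines a closed form on $\mathcal E$. We integrate it over two sections.

\emph{Step 1: a Riemannian section.} Choose a smooth Riemannian metric on $M$ with area form $\vol$. For $w=(x,[v])$, let $(u_1,u_2)$ be the positive orthonormal frame with $u_1\in[v]$, and put $E_i=d\hat x(u_i)$. The matrix $g'=(E_1,E_2,\hat x)$ has determinant one, and
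$$g_0=(\tfrac12\hat x+E_1,\ E_2,\ \tfrac12\hat x-E_1)$$
is a section of $\mathcal E$. It differs from $g'$ by a constant matrix on the right. So $g_0^*\Theta=\tr(A'\wedge A'\wedge A')$, where $A'=g'^{-1}dg'$.

Rotating $w$ by an angle $\theta$ multiplies $g'$ on the right by $\exp(\theta R)$, where $R$ generates the rotations of the first two coordinates. Since $\tr R^2=-2$, the form $\vartheta=-\frac12\tr(RA')$ is a connection form on the circle bundle $HM$. From $dA'=-A'\wedge A'$ we get
$$i_{\partial_\theta}\,g_0^*\Theta=3\tr(RA'\wedge A')=6\,d\vartheta .$$
Hence $g_0^*\Theta=6\,\vartheta\wedge d\vartheta$. The Euler number of $HM$ is $\chi(M)$, so
\begin{equation}\label{first}
\Big|\int_{HM}g_0^*\Theta\Big|=24\pi^2|\chi(M)| .
\end{equation}

\emph{Step 2: a section adapted to the flow.} The map $b:\partial\Omega^\circ\to\partial\Omega$ is an orientation preserving homeomorphism. Parametrize its graph counterclockwise, as $(\xi(s),b(s))$, by the \emph{sum} of the arc lengths of the two curves. Then $\xi(s)$ and $b(s)$ are both Lipschitz. An element of $\Gamma$ distorts each arc length by a bounded factor, so it is bi-Lipschitz in $s$.

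Let $s^\pm$ be the parameters of $w^\pm$. In the coordinates $(s^-,s^+,\tau)$ on $H\Omega$, the group $\Gamma$ acts by locally bi-Lipschitz maps preserving the orientation. These coordinates make $HM$ a closed oriented Lipschitz manifold.

Write $\bb=(b,1)$, and let $\ell=(-\xi,1)$ be the corresponding linear form on $\R^3$. Almost everywhere,
\begin{equation}\label{legendre}
\ell(\bb)=\ell(\dot\bb)=\dot\ell(\bb)=0,\qquad\ell\times\dot\ell=\det(\xi,\dot\xi)\,\bb .
\end{equation}
A superscript $\pm$ means evaluation at $s^\pm$. Define a section $g_1=(e_1,e_2,e_3)$ by
$$e_1=e^\psi\tau\,\bb^+,\qquad e_3=e^\psi(1-\tau)\,\bb^-,\qquad e_2\in\ker\ell^+\cap\ker\ell^-,$$
with $e_2$ scaled so that $\det g_1=1$. This is possible because $\ell^-(\bb^+)$ and $\ell^+(\bb^-)$ are positive.

The section $g_1$ is Lipschitz in our coordinates. The integral of a smooth closed form over a Lipschitz cycle depends only on the singular homology class of the cycle. Hence $\int g_1^*\Theta=\int g_0^*\Theta$.

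\emph{Step 3: the integral over $g_1$.} Let $(e^i)$ be the dual basis, so that $A_{ij}=e^i(de_j)=-de^i(e_j)$. By (\ref{legendre}), $de_1$ takes values in $\ker\ell^+=\langle e_1,e_2\rangle$. So $A_{31}=0$, and likewise $A_{13}=0$. Expanding the trace,
$$g_1^*\Theta=3(A_{11}-A_{22})\wedge A_{12}\wedge A_{21}+3(A_{33}-A_{22})\wedge A_{32}\wedge A_{23}.$$
The flip $(s^-,s^+,\tau)\mapsto(s^+,s^-,1-\tau)$ preserves the orientation and replaces $g_1$ by $(e_3,-e_2,e_1)$. It exchanges the two terms, so they have the same integral.

Put $L=\ell^-(\bb^+)$ and $a=e^\psi\tau$. Then $e_1=a\bb^+$ and $e^1=\ell^-/(aL)$, so
$$A_{12}=-\frac{\dot\ell^-(e_2)}{aL}\,ds^-,\qquad A_{21}=a\,e^2(\dot\bb^+)\,ds^+ .$$
We can write $e_2=c\,\ell^-\times\ell^+$ and $e^2=c'\,\bb^-\times\bb^+$. The relation $e^2(e_2)=1$ gives $cc'L\,\ell^+(\bb^-)=-1$. By (\ref{legendre}),
$$\dot\ell^-(e_2)=-c\det(\xi^-,\dot\xi^-)\,\ell^+(\bb^-),\qquad
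e^2(\dot\bb^+)=c'\det(b^+-b^-,\dot b^+).$$
Therefore $A_{12}\wedge A_{21}=-G\,ds^-\wedge ds^+$, where
$$G=\frac{\det(\xi^-,\dot\xi^-)\,\det(b^+-b^-,\dot b^+)}{L^2}\geq0 .$$

We compare this with (\ref{measure}). There $d\sigma=\det(\xi^-,\dot\xi^-)\,ds^-$ and $\ell_\xi(x)=\tau L$. For fixed $s^-$, the area formula gives
$$dx=\tau\det(b^+-b^-,\dot b^+)\,ds^+d\tau .$$
With (\ref{time}) we obtain $m=G\,ds^-ds^+dt$.

Finally $\tr A=0$, so along the flow
$$(A_{11}-A_{22})(\partial_t)=(2A_{11}+A_{33})(\partial_t)
=\partial_t\log\big(e^{3\psi}\tau^2(1-\tau)\big)=\Lambda .$$
Thus $|\int g_1^*\Theta|=6\,|\int\Lambda\,dm|$. Together with (\ref{first}), this proves (\ref{goal}).
\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{shape}]
Combine Theorem \ref{surface} with the relation $\alpha_{SRB}=2/h_{SRB}$ of \cite{FK1}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{varying}]
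By (\ref{funk}), the ratio $q=W(K_x)/|K_x|$ is a well defined continuous function on $\mathcal B_n$. Formula (\ref{formula}) reads
$$h_{SRB}(M)=2\,\frac{n-\int q\,d\nu_M}{1+\int q\,d\nu_M},$$
which gives the first assertion.

If $K$ is not a simplex, a translate of $-K$ lies in $rK$ for some $r<n$ \cite[\S6.1]{Gr}. By monotonicity of mixed volumes, $W(K)<n|K|$. If $K$ is a simplex with centroid $0$ and $u$ is a facet normal, then the support function at $-u$ is $n$ times its value at $u$. So $W(K)=n|K|$.

Now $K_x$ is a simplex exactly when $\Omega$ is one, and all pointed simplices are projectively equivalent. Hence $q\leq n$ on the compact space $\mathcal B_n$, with equality at that single point. This gives the second assertion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{extremal}]
Suppose that $b(\xi)$ is defined and smooth. A segment of $\partial\Omega^\circ$ containing $\xi$ lies in the unique supporting hyperplane at $\xi$. So all its points define supporting hyperplanes of $\Omega$ at $b(\xi)$, and the segment is trivial. By Proposition \ref{smooth}, almost every point of $\partial\Omega^\circ$ is therefore strongly extremal. In particular the dual manifold has rank one. Applying the same conclusion to the dual manifold proves the corollary.
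\end{proof}

\end{document}
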